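\documentclass{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\renewcommand\P{{\mathbf{P}}}
\newcommand\R{{\mathbf{R}}}
\newcommand\Z{{\mathbf{Z}}}
\newcommand\Q{{\mathbf{Q}}}
\newcommand\C{{\mathbf{C}}}
\newcommand\E{{\mathbf{E}}}
\newcommand\V{{\mathcal{V}}}
\newcommand\rk{{\operatorname{rk}}}
\newcommand\spn{{\operatorname{sp}}}
\newcommand\supp{{\operatorname{supp}}}
\newcommand\eps{\varepsilon}

\theoremstyle{plain}
  \newtheorem{theorem}[subsection]{Theorem}
  \newtheorem{lemma}[subsection]{Lemma}
  \newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{remark}
  \newtheorem{remark}[subsection]{Remark}
\theoremstyle{definition}
  \newtheorem{definition}[subsection]{Definition}

\begin{document}

\title[The singularity problem on an algebraic variety]
{The singularity problem on an algebraic variety and low rank recovery from random signs}
\author{Claude}
\date{Autonomous unpublished manuscript}

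\begin{abstract}
Let $X\subset \C^N$ be an algebraic cone of dimension $k$ and degree $D$, and let $A$
be a $k\times N$ matrix of independent random signs. We show that the kernel of $A$
contains a non-zero point of $X$ with probability at most $D(1/2+o(1))^k$, uniformly
in $N$ and $X$. Both the factor $D$ and the base $1/2$ are optimal. The case $X=\C^k$
is Tikhomirov's theorem on the singularity of random sign matrices.

We also prove that, with high probability, $4r(n-r)$ random sign measurements
determine every complex $n\times n$ matrix of rank at most $r$, for each $r\le n/2$.
No system of linear measurements can do this with fewer. This count was previously
known to be attained by generic and by continuously distributed measurements.
\end{abstract}

\maketitle

\section{Introduction}

By a \emph{cone} we mean the common zero set in $\C^N$ of a family of homogeneous
polynomials. If $X$ is a cone of dimension $k$, then a generic $k\times N$ matrix $A$
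satisfies
\begin{equation}\label{eqn:avoid}
X\cap \ker A=\{0\},
\end{equation}
and no matrix with fewer than $k$ rows does. In algebra this is the Noether
normalization lemma, since \eqref{eqn:avoid} says that $A:X\to\C^k$ is a finite map.
In signal recovery it determines the number of measurements that one needs. For
instance, a linear map is injective on the complex $n\times n$ matrices of rank at most
$r\le n/2$ exactly when \eqref{eqn:avoid} holds for the cone of matrices of rank at
most $2r$, and that cone has dimension $4r(n-r)$.

A gaussian matrix is generic with probability one. The simplest matrices to store and
to apply, however, have entries $\pm1$, and for them genericity gives no information.
There are only finitely many sign matrices, and a hypersurface may contain all of
them. The matrices that violate \eqref{eqn:avoid} form a hypersurface whose degree,
in the example above, is exponentially large in $n$ already for $r=1$.

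\vskip2mm
{\bf Question.} (The dimension count for discrete matrices) For which cones $X$ of
dimension $k$ does a random $k\times N$ sign matrix satisfy \eqref{eqn:avoid} with high
probability? In particular, do $4r(n-r)$ random sign measurements determine all
matrices of rank at most $r$?
\vskip2mm

When $X=\C^k$, this asks whether a square random sign matrix is invertible, a problem
with a long history. To our knowledge the non-linear case has remained open. We show
that the answer is positive whenever the degree of $X$ is at most $(2-\eps)^k$, and that
the base $2$ cannot be increased. We also answer the second question in the
affirmative for all $r$. Small $r$ needs an additional argument, because the degree is
then $(2-o(1))^k$.

\vskip2mm

We use the following conventions. The dimension of a cone is its dimension as a subset
of $\C^N$. Its degree is the sum of the degrees of the irreducible components of the
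associated projective variety. The cone $\{0\}$ is never counted as irreducible. We
write $b\cdot x=\sum_i b_ix_i$ and identify $b$ with this linear form. A vector indexed
by a subset of $[N]=\{1,\dots,N\}$ is extended by zeros.

Fix a set $\Sigma$ of $q\ge2$ integers; the main example is $\Sigma=\{-1,1\}$. A
\emph{$\Sigma$-random matrix} has independent entries, each uniform on $\Sigma$. All
constants may depend on $\Sigma$. The symbols $O$, $\Omega$ and $o$ refer to the limit
$k\to\infty$, and are uniform in $N$ and $X$ unless a growth condition on $N$ is stated.

\section{Previous results}\label{section:previous}

We begin with continuous measurements. Given $n\times n$ matrices $B_1,\dots,B_m$,
consider the map
\begin{equation}\label{eqn:measure}
x\mapsto (B_1\cdot x,\dots,B_m\cdot x),\qquad x\in\C^{n\times n}.
\end{equation}
Eldar, Needell and Plan \cite{ENP} proved that $4r(n-r)$ gaussian measurements almost
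surely determine all real matrices of rank at most $r$. Their proof requires
$\P(|B_i\cdot x|<t)=O(t)$ for unit $x$, which excludes every discrete distribution.
Xu \cite{Xu} showed that the count is exact over the complex numbers.

\begin{theorem}\label{theorem:generic}\cite{ENP,Xu}
Let $1\le r\le n/2$. If $m\ge 4r(n-r)$, then for generic $B_1,\dots,B_m$ the map
\eqref{eqn:measure} is injective on the complex matrices of rank at most $r$. If
$m<4r(n-r)$, it is not injective there for any choice of the $B_i$.
\end{theorem}

Results of this kind for other algebraic models, again with generic measurements, are
given in \cite{BGMV,GGU}. For random signs, Cand\`es and Plan \cite{CP} proved that
$Cnr$ measurements suffice, where $C$ is a large constant. They establish a restricted
isometry property, which yields stable recovery but does not identify the exact count.

For a general cone of degree $D$, the standard tool is the Chow form, a polynomial in
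$A$ that vanishes exactly when \eqref{eqn:avoid} fails (see \cite{ES,GM}). It has degree
at most $D$ in each entry, so a good matrix with entries in $\Sigma$ exists once $q>D$.
The Schwartz--Zippel lemma bounds the failure probability by
\begin{equation}\label{eqn:SZ}
kD/q.
\end{equation}
Neither statement is useful for a fixed alphabet and large $D$. Explicit families of
subspaces that avoid varieties are constructed in \cite{Guo,AG}, where the aim is to
keep the family small rather than the alphabet.

Far more is known when $X=\C^k$. Koml\'os \cite{Kom} showed that the singularity
probability tends to zero, and Kahn, Koml\'os and Szemer\'edi \cite{KKS} showed that it
is exponentially small. The base was lowered to $3/4$ by Tao and Vu \cite{TVsing} and
to $1/\sqrt2$ by Bourgain, Vu and Wood \cite{BVW}. The correct base was found by
Tikhomirov.

\begin{theorem}\label{theorem:Tik}\cite{Tik}
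A $k\times k$ random sign matrix is singular with probability $(1/2+o(1))^k$.
\end{theorem}

Jain, Sah and Sawhney \cite{JSS} treated other finitely supported distributions. A
recent preprint of Hu, Song and Wu \cite{HSW} obtains the asymptotic formula
$(2+o(1))k^22^{-k}$ for signs. All of these results concern the linear case.

\section{Main results}\label{section:main}

Our first result extends Theorem \ref{theorem:Tik} to all cones. In effect it replaces
the denominator $q$ in \eqref{eqn:SZ} by $q^{k-o(k)}$. We allow an arbitrary deterministic
shift, as this costs nothing in the proof.

\begin{theorem}\label{theorem:main}
Let $X\subset\C^N$ be a cone of dimension at most $k$ and degree $D$. Let $A$ be the sum
of a deterministic complex $k\times N$ matrix and a $\Sigma$-random matrix. Then
$$\P(X\cap\ker A\ne\{0\})\le D\,\Big(\frac1q+o(1)\Big)^k,$$
where the term $o(1)$ depends only on $k$ and $\Sigma$.
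\end{theorem}

The next result is the discrete counterpart of Theorem \ref{theorem:generic}.

\begin{theorem}\label{theorem:rank}
There are absolute constants $c_1,c_2>0$ with the following property. Let $n$ be large,
let $1\le r\le n/2$, and put $k=4r(n-r)$. Let $B_1,\dots,B_k$ be independent $n\times n$
random sign matrices. Then the map \eqref{eqn:measure} fails to be injective on the
complex matrices of rank at most $r$ with probability at most $e^{-c_1k}$. If
$r\le c_2n$, the probability of failure equals
$$(1+o(1))\,n^4\,2^{-k}.$$
\end{theorem}

The last expression is the probability that two of the $n^2$ positions carry equal
signs in every $B_i$, or opposite signs in every $B_i$.

Cones whose degree is too large for Theorem \ref{theorem:main} can be handled by
adding rows. Each new row absorbs a factor of about $q^k$ in the degree.

\begin{theorem}\label{theorem:extra}
Fix an integer $j\ge0$ and a constant $c>0$, and suppose that $\log N=o(k)$. Let
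$X\subset\C^N$ be a cone of dimension at most $k$ and degree at most $q^{(j+1-c)k}$.
Let $A$ be the sum of a deterministic complex $(k+j)\times N$ matrix and a
$\Sigma$-random matrix. Then \eqref{eqn:avoid} holds with probability
$1-\exp(-\Omega(k))$.
\end{theorem}

The dependence on the degree is sharp in both general theorems.

\begin{theorem}\label{theorem:construction} Let $k\ge2$.
\begin{itemize}
\item[(i)] For every $D\ge1$ there is a cone of dimension $k$ and degree $D$ for which a
$\Sigma$-random matrix with $k$ rows violates \eqref{eqn:avoid} with probability at least
$\frac12\min(1,Dq^{-k})$.
\item[(ii)] For every $j\ge0$ there is a cone in $\C^{k+j+1}$, of dimension $k$ and
degree at most $q^{(j+1)(k+j+1)}$, for which every matrix with $k+j$ rows and entries in
$\Sigma$ violates \eqref{eqn:avoid}.
\end{itemize}
\end{theorem}

We record two consequences. The first follows at once from Theorem \ref{theorem:main}
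and Theorem \ref{theorem:construction}(ii). It replaces the condition $q>D$ for Noether
normalization by, essentially, $q>D^{1/k}$.

\begin{corollary}
Fix $0<\eps<1$ and let $k$ be large. Every cone of dimension $k$ and degree at most
$(q-\eps)^k$ has a finite linear map to $\C^k$ with all coefficients in $\Sigma$. Some
cone of dimension $k$ and degree at most $q^{k+1}$ has no such map.
\end{corollary}

\begin{corollary}
Fix $d\ge1$. Let $X\subset \C^N$ be the closure of the image of a map whose coordinates
are homogeneous polynomials of degree $d$. Put $k=\dim X$ and suppose that
$\log N=o(k)$. Then a random sign matrix with $k+\lfloor\log_2d\rfloor$ rows satisfies
\eqref{eqn:avoid} with probability $1-\exp(-\Omega(k))$.
\end{corollary}

\begin{proof}
The restriction of the map to a generic affine subspace of dimension $k$ still has dense
image in $X$. B\'ezout's inequality therefore gives $\deg X\le d^k$ (see
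\cite[Chapter 8]{BCS}). Apply Theorem \ref{theorem:extra} with
$j=\lfloor\log_2 d\rfloor$.
\end{proof}

For example, let $k\le 2r(3n-2)$ be the dimension of the closure of the set of
$n\times n\times n$ tensors of rank at most $2r$. With high probability, $k+1$ random sign
measurements determine all such tensors of rank at most $r$.

\begin{remark}
These theorems concern uniqueness only. They give neither a stability estimate nor an
efficient recovery algorithm. The alphabet is fixed, and we do not claim that the term
$o(1)$ is uniform in $\Sigma$. Theorem \ref{theorem:rank} applies in particular to real
matrices, but for those $4r(n-r)$ is not always the least possible count \cite{Xu}.
\end{remark}

We now outline the method. The points $x$ of $X$ are sorted by the largest atom $p(x)$ of
the inner product of $x$ with a random row. Poor points, for which $p(x)$ is very small,
are handled by B\'ezout's theorem. To treat the rich points with $p(x)\approx\rho$, we cut
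$X$ by auxiliary random hyperplanes. Each cut saves a factor of about $\rho$ in the
probability of meeting $\ker A$, and costs the reciprocal of the probability that the
hyperplane passes through $x$. So we must find $\Omega(k)$ hyperplanes, each passing
through $x$ with probability much larger than $\rho$ and each lowering the dimension.

Several ideas come from the linear theory. The comparison of a row with a lazier one is
due to Kahn, Koml\'os and Szemer\'edi \cite{KKS} and rests on a Fourier argument of
Hal\'asz \cite{Hal}. Tao and Vu \cite{TVsing} showed that the vectors which resist such a
comparison have bounded rank; Lemma \ref{lemma:increment} plays this role here. Sorting
rich vectors according to whether their concentration probability jumps or remains stable
between consecutive scales is a device from \cite{TVsmooth}; our scales are sets of
coordinates. Counting rich vectors one coordinate at a time, while following the largest
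atom, is close to Tikhomirov's inversion of randomness \cite{Tik}. We do not use any of
the singularity theorems as an input, so we obtain in particular an elementary proof of
Theorem \ref{theorem:Tik}.

Section \ref{section:examples} gives the examples. Sections \ref{section:cut} and
\ref{section:conc} develop the geometric and the probabilistic tools. Sections
\ref{section:reductions}--\ref{section:stable} prove the main estimate on rich vectors,
and the last two sections deduce the theorems above from it.

\section{Theorem \ref{theorem:construction}: The role of the degree}
\label{section:examples}

For (i), take $N=kD$ and let $X$ be the union of $D$ coordinate subspaces of dimension
$k$ with disjoint supports. The matrix splits into $D$ independent square blocks, and
\eqref{eqn:avoid} fails if the first two rows of some block agree. The probability of
this is
$$1-(1-q^{-k})^D\ge \tfrac12\min(1,Dq^{-k}).$$

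For (ii), take $N=k+j+1$. For each $(j+1)\times N$ matrix with entries in $\Sigma$,
choose a subspace of dimension $k$ inside its kernel, and let $X$ be the union of these
subspaces. Let $A$ have $k+j$ rows and entries in $\Sigma$. Its first $j+1$ rows vanish
on one of the subspaces, and the remaining $k-1$ rows have a common non-zero solution
there.

\section{Cutting by random hyperplanes}\label{section:cut}

From now on, $A$ is the sum of a deterministic $m\times N$ matrix and a $\Sigma$-random
matrix. For $E\subset\C^N\setminus\{0\}$ put
$$\pi(E):=\P(E\cap\ker A\ne\emptyset).$$
Since $A$ takes finitely many values, this is defined for every set $E$.

\begin{definition}[Concentration probability]
Let $R$ be uniform on $\Sigma^N$, and let $R_S$ be its restriction to $S\subset[N]$. For
$x\in\C^N$ put
$$p_S(x):=\max_{z\in\C}\P(R_S\cdot x=z),\qquad p(x):=p_{[N]}(x).$$
\end{definition}

By conditioning, $p_T(x)\le p_S(x)$ if $S\subset T$, and $p(x)\le1/q$ if $x\ne0$. Each row
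of $A$ vanishes at $x$ with probability at most $p(x)$.

Let $V$ be an irreducible cone of dimension $e\ge2$, and let $Y$ be a linear form with
$Y|_V\ne0$. We call the irreducible components of $V\cap\{Y\cdot x=0\}$ the
\emph{sections} of $V$ by $Y$. They have dimension $e-1$, and by B\'ezout's theorem
\cite[Lecture 18]{Harris} their degrees add up to at most $\deg V$.

\begin{lemma}[B\'ezout bound]\label{lemma:bezout}
Let $V$ be an irreducible cone of dimension $e\le m+1$. If $E\subset V\setminus\{0\}$
and $p(x)\le\sigma$ for all $x\in E$, then
$$\pi(E)\le\binom m{e-1}\sigma^{m+1-e}\deg V.$$
\end{lemma}

\begin{proof}
Assume that $E$ is not empty. If $e=1$, then $V$ is a line and $\pi(E)\le\sigma^m$. If
$e=m+1$, the claim is trivial. Otherwise we use induction on $m$ and expose the first row.
It vanishes identically on $V$ with probability at most $\sigma$, since it must then
vanish at a fixed point of $E$. In that case we apply the induction hypothesis to $V$. In
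the other case we apply it to each section of $V$ by the first row. This gives
$$\frac{\pi(E)}{\deg V}\le
\sigma\binom{m-1}{e-1}\sigma^{m-e}+\binom{m-1}{e-2}\sigma^{m+1-e}
=\binom m{e-1}\sigma^{m+1-e}.$$
\end{proof}

\begin{lemma}[Random cut]\label{lemma:cut}
Let $V$ be an irreducible cone of dimension at least two, and let
$E\subset V\setminus\{0\}$ be non-empty. Let $Y$ be a random linear form taking finitely
many values, such that
$$\P(Y\cdot x=0\hbox{ and }Y|_V\ne0)\ge\theta>0\quad\hbox{for all }x\in E.$$
Then
$$\frac{\pi(E)}{\deg V}\le\frac1\theta\max_{U}\frac{\pi(E\cap U)}{\deg U},$$
where $U$ ranges over the sections of $V$ by the values of $Y$.
\end{lemma}

\begin{proof}
Fix $A$. If $\ker A$ contains a point $x\in E$, then with probability at least $\theta$
this point lies on a section of $V$ by $Y$. Hence
$$\theta\,\mathbf 1_{E\cap\ker A\ne\emptyset}\le
\E_Y\,\mathbf 1_{Y|_V\ne0}\sum_U\mathbf 1_{E\cap U\cap\ker A\ne\emptyset},$$
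the sum being over the sections by $Y$. Now average over $A$ and use
$\sum_U\deg U\le\deg V$.
\end{proof}

To ensure that $Y|_V\ne0$, we use an observation of Odlyzko \cite{Odl}. For
$S\subset[N]$, let $\rk_V(S)$ be the dimension of the space of functions on $V$ spanned
by the coordinates $x_i$, $i\in S$. Put $\spn(V):=\rk_V([N])$. This is the dimension of
the linear span of $V$, so $\spn(V)\ge\dim V$.

\begin{lemma}\label{lemma:odlyzko}
Let $Y$ be supported on $S$. Suppose that the $Y_i$, $i\in S$, are independent and have no
atom of mass greater than $a$. Then $\P(Y|_V=0)\le a^{\rk_V(S)}$.
\end{lemma}

\begin{proof}
Choose $\rk_V(S)$ coordinates in $S$ which are linearly independent on $V$, and condition
on the other entries of $Y$. At most one choice of the remaining entries gives $Y|_V=0$.
\end{proof}

\section{Concentration bounds}\label{section:conc}

For $x\in\C^N$ and almost every $\lambda\in\C$, the real vector
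$y=\operatorname{Re}(\lambda x)$ satisfies
\begin{equation}\label{eqn:model}
b\cdot y=0\iff b\cdot x=0\qquad\hbox{for all }b\in\Z^N.
\end{equation}
We call such a $y$ a \emph{real model} of $x$. Clearly $p_S(y)=p_S(x)$ for every $S$.

Let $\Delta$ be the diameter of $\Sigma$. We recall the Erd\H os--Littlewood--Offord
inequality \cite{Erd}, in the form due to Kolmogorov and Rogozin \cite{Rog}. If
$y\in\R^N$ and $|y_i|\ge u>0$ for at least $\ell$ indices $i\in T$, then
\begin{equation}\label{eqn:LO}
\sup_{z\in\R}\P(|R_T\cdot y-z|\le\Delta u)=O(\ell^{-1/2}).
\end{equation}
Applying this to a real model, we get
\begin{equation}\label{eqn:support}
p(x)=O(|\supp\, x|^{-1/2})\qquad\hbox{for }x\in\C^N\setminus\{0\}.
\end{equation}

The first lemma is a form of the comparison in \cite{Hal,KKS}. We prove it because we
need a version that holds however small $p(x)$ is.

\begin{lemma}[Lazy rows]\label{lemma:lazy}
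Let $G\ge2$ be an integer and put $\mu=1/(32G^2)$. Let $Y$ have independent entries, each
equal to $0$ with probability $1-\mu$ and otherwise distributed as $\xi-\xi'$, where
$\xi,\xi'$ are independent and uniform on $\Sigma$. If $p(x)\le1/(2G^2)$, then
$\P(Y\cdot x=0)\ge G\,p(x)$.
\end{lemma}

\begin{proof}
Choose a $\Q$-linear map from the $\Q$-span of the $x_i$ to $\Q$ which kills none of the
finitely many non-zero numbers $b\cdot x$ with $b\in(\Sigma-\Sigma)^N$. Applying this map
and clearing denominators, we may assume that $x\in\Z^N$. For $\theta\in\R/\Z$ put
$$s_i(\theta)=\E\sin^2(\pi\theta(\xi-\xi')x_i),\qquad
h(\theta)=\Big(\sum_is_i(\theta)\Big)^{1/2}.$$
The function $h$ is continuous, $h(0)=0$, and $h(\theta+\theta')\le h(\theta)+h(\theta')$
by Minkowski's inequality. Write $P=\P(Y\cdot x=0)$ and $\ell=2G$, so that
$4\mu=1/(2\ell^2)$. Fourier inversion gives
$$p(x)\le\int\prod_i(1-2s_i)^{1/2}\le\int e^{-h^2},\qquad
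P=\int\prod_i(1-2\mu s_i)\ge\int e^{-h^2/(2\ell^2)}.$$

Let $H=\max h$, and let $\nu(t)$ be the measure of $\{h\le t\}$. The $\ell$-fold sumset of
$\{h\le t\}$ lies in $\{h\le\ell t\}$, which has measure less than one if $\ell t<H$.
Non-empty closed sets $F,F'\subset\R/\Z$ satisfy $|F+F'|\ge\min(1,|F|+|F'|)$ (see
\cite{Mac}). Hence $\nu(\ell t)\ge\ell\nu(t)$ for $0\le t<H/\ell$, and
\begin{align*}
p(x)\le\int_0^\infty\nu(t)\,2te^{-t^2}dt
&\le\frac1\ell\int_0^\infty\nu(\ell t)\,2te^{-t^2}dt+e^{-H^2/\ell^2}\\
&=\frac1\ell\int e^{-h^2/\ell^2}+e^{-H^2/\ell^2}\le\frac P\ell+P^2.
\end{align*}
If $P\le1/\ell$, this gives $p(x)\le P/G$. Otherwise $P>1/(2G)\ge G\,p(x)$.
\end{proof}

Next we show that a set which obeys many linear equations becomes much denser when a
small proportion of the coordinates is frozen.

\begin{lemma}[Density increment]\label{lemma:increment}
Let $Z\subset\Sigma^S$ be a non-empty set whose affine hull has codimension $d$ in
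$\R^S$, and let $2\le u\le|S|$ be an integer. There are $T\subset S$ with $|T|=u$ and
$\beta\in\Sigma^T$ such that
$$\P(R_S\in Z\mid R_T=\beta)\ge c\,(d-1)\frac{u^2}{|S|^2}\,\P(R_S\in Z),$$
where $c>0$ depends only on $\Sigma$.
\end{lemma}

\begin{proof}
Let $\eta_i$ be $R_i$ normalized to have mean zero and variance one, and put
$\kappa=\E\eta_i^4\ge1$. Define
$$\phi=\frac{\mathbf 1_{R_S\in Z}}{\P(R_S\in Z)},\qquad
\Gamma_{ij}=\E\,\phi\,(\eta_i\eta_j-\mathbf 1_{i=j})\quad(i,j\in S).$$
The real vectors $v$ such that $v\cdot\eta=0$ whenever $R_S\in Z$ form a space of
dimension at least $d-1$. Each of them satisfies $\Gamma v=-v$. As $\Gamma$ is symmetric,
it follows that $\sum_{i\le j}\Gamma_{ij}^2\ge(d-1)/2$.

The functions $\eta_i\eta_j-\mathbf 1_{i=j}$, for $i\le j$, are pairwise orthogonal and
have squared norm at most $\kappa$. Put $\phi_T=\E(\phi\mid R_T)$. Since $\phi_T\ge0$ has
mean one, Bessel's inequality gives
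$$\max\phi_T\ge\E\phi_T^2\ge\frac1\kappa\sum_{i\le j,\ i,j\in T}\Gamma_{ij}^2.$$
A random subset $T$ of size $u$ contains any given $i$ and $j$ with probability at least
$u^2/(2|S|^2)$. So the claim holds for some $T$, with $c=1/(4\kappa)$.
\end{proof}

Finally, suppose that adding a block of coordinates hardly changes the concentration
probability. Then most of the new coordinates can be found in a short list determined by
the old ones. For $y\in\R^N$, call $z$ a \emph{popular value} for $S$ if
$\P(R_S\cdot y=z)\ge p_S(y)/2$.

\begin{lemma}[Short lists]\label{lemma:list}
Let $0<\delta<1$, and let $k$ be large in terms of $\delta$. Let $y\in\R^N$, and let $S,T$
be disjoint sets with
$$p_S(y)\ge\rho>0,\qquad p_{S\cup T}(y)\ge(1-\delta)p_S(y).$$
List the set $Q$ of popular values for $S$ in increasing order. Then there is $z_T\in Q$
with the following property. For all but $5\delta|T|+2\sqrt k$ indices $i\in T$, there is a
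non-zero $d_i\in\Sigma-\Sigma$ such that $z_T+d_iy_i$ belongs to $Q$ and is at most
$k^{-1/5}/\rho$ places away from $z_T$ in the list.
\end{lemma}

\begin{proof}
Put $f(z)=\P(R_S\cdot y=z)$, and note that $|Q|\le2/\rho$. Let $z$ be a most likely value
of $R_{S\cup T}\cdot y$. For $\beta$ uniform on $\Sigma^T$, put $v(\beta)=z-\beta\cdot y$.
Then $\E f(v(\beta))\ge(1-\delta)\max f$, and so
$$\P(v(\beta)\notin Q)\le2\delta.$$
Fix a permutation $\tau$ of $\Sigma$ without fixed points. Let $\beta^i$ be obtained from
$\beta$ by replacing $\beta_i$ with $\tau(\beta_i)$. Then $\beta^i$ is also uniform, and
$$v(\beta^i)=v(\beta)+d_iy_i,\qquad d_i:=\beta_i-\tau(\beta_i)\ne0.$$
Call $i$ \emph{good} if $v(\beta)$ and $v(\beta^i)$ both belong to $Q$ and are at most
$k^{-1/5}/\rho$ places apart.

Set aside $\lceil\sqrt k\rceil$ indices of $T$ with the largest $|y_i|$ (all of $T$, if it
is smaller), and let $i$ be any other index. If $y_i=0$, then $i$ is good with probability
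at least $1-2\delta$. If $y_i\ne0$, then by \eqref{eqn:LO} the expected number of points of
$Q$ within distance $\Delta|y_i|$ of $v(\beta)$ is $O(k^{-1/4}/\rho)$. By Markov's
inequality, this number exceeds $k^{-1/5}/\rho$ with probability
$O(k^{-1/20})\le\delta$. Thus $i$ is good with probability at least $1-5\delta$.

Choose $\beta$ for which at most $5\delta|T|+2\sqrt k$ indices are not good, and put
$z_T=v(\beta)$. If no index is good, take any $z_T\in Q$ instead.
\end{proof}

\section{Rich vectors: preliminary reductions}\label{section:reductions}

All of the upper bounds in Section \ref{section:main} rest on the following estimate.

\begin{theorem}[Rich vectors avoid the kernel]\label{theorem:rich}
Let $0<\eps<1$ and $L\ge q$. There are constants $\rho_0>0$ and $K\ge1$ such that, for all
large $k$, all $k\le m\le2k$ and every irreducible cone $X$ of dimension $k$, the
following statements hold.
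\begin{itemize}
\item[(i)] $\pi(\{x\in X: q^{-(1-\eps)k}\le p(x)\le\rho_0\})\le L^{-k}\deg X$.
\item[(ii)] If every irreducible cone $V\subset X$ with $\dim V\ge3k/4$ has
$\spn(V)\ge Kk$, then $\pi(\{x\in X: L^{-k}\le p(x)\le\rho_0\})\le L^{-k}\deg X$.
\end{itemize}
\end{theorem}

To begin the proof, put $\gamma=\eps/10$. Fix $\rho\le\rho_0$, with
$\rho\ge q^{-(1-\eps)k}$ in case (i) and $\rho\ge L^{-k}$ in case (ii). Thus
$\rho\ge L^{-k}$ in both cases. We shall have $\rho_0<1/2$. Let
$$E_\rho=\{x\in X:\rho\le p(x)\le2\rho\}.$$
For an irreducible cone $V\subset X$ and a set $E\subset E_\rho$, define the \emph{weight}
$$w(E,V):=\frac{\pi(E\cap V)}{\rho^{\,m+1-\dim V}\deg V}.$$
It is enough to show that
\begin{equation}\label{eqn:goal}
w(E_\rho,X)\le L^{-k}.
\end{equation}
Indeed, this gives $\pi(E_\rho)\le\rho L^{-k}\deg X$, and a dyadic sequence of values
$\rho\le\rho_0$ has sum at most $2\rho_0<1$.

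Weights obey three rules.
\begin{itemize}
\item[(W1)] \emph{Stopping.} Lemma \ref{lemma:bezout} with $\sigma=2\rho$ gives
$w(E,V)\le4^m\le16^k$.
\item[(W2)] \emph{Splitting.} If $E\cap V$ is covered by sets $E_1,\dots,E_\ell$, then
$w(E,V)\le\ell\max_iw(E_i,V)$.
\item[(W3)] \emph{Cutting.} Say that $Y$ \emph{cuts $(E,V)$ with gain $g$} if
$$\P(Y\cdot x=0\hbox{ and }Y|_V\ne0)\ge g\rho\quad\hbox{for all }x\in E\cap V.$$
If this holds and $E\cap V\ne\emptyset$, then Lemma \ref{lemma:cut} provides a section $U$
of $V$, by a value of $Y$, such that $w(E,V)\le g^{-1}w(E,U)$.
\end{itemize}
To \emph{make a cut} means to replace $V$ by this section $U$. If the current cone ever
contains no point of $E$, its weight is zero and the bound we seek is trivial. We
therefore ignore this possibility.

\vskip2mm

The first reduction is to cones with a small linear span. Choose an integer $G_0\ge2$
with $16(G_0-1)^{-\gamma}\le1/L$. Let $Y$ and $\mu$ be as in Lemma \ref{lemma:lazy} with
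$G=G_0$. We require $2\rho_0\le1/(2G_0^2)$, and we choose $K\ge1$ with
$(1-\mu/2)^K\le1/L$. The entries of $Y$ have no atom of mass greater than $1-\mu/2$. So if
$\spn(V)\ge Kk$, then Lemma \ref{lemma:odlyzko} gives
$$\P(Y|_V=0)\le L^{-k}\le\rho.$$
Together with Lemma \ref{lemma:lazy}, this shows that $Y$ cuts $(E_\rho,V)$ with gain
$G_0-1\ge1$.

Starting from $X$, make such cuts until either $\lceil\gamma k\rceil$ cuts have been made or
$\spn(V)<Kk$. In the first case \eqref{eqn:goal} follows from (W1). Otherwise we have
found $V$ with
\begin{equation}\label{eqn:narrow}
\dim V\ge(1-\gamma)k,\qquad\spn(V)<Kk,\qquad w(E_\rho,X)\le w(E_\rho,V).
\end{equation}
The hypothesis of (ii) excludes this, so (ii) is proved. From now on
$\rho\ge q^{-(1-\eps)k}$.

\vskip2mm

On a non-linear cone, a single cut may lower the span by far more than one. We allow for
this by an induction on the span. Put
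$$J=\lceil K/\gamma\rceil,\qquad t=\lfloor\gamma k/J\rfloor.$$
For $0\le j\le J$, let $\V_j$ be the family of irreducible cones $V\subset X$ with
$$\dim V\ge(1-\gamma)k-jt,\qquad\spn(V)\le(K-j\gamma)k.$$
All of these have dimension at least $(1-2\gamma)k$, and $\V_J$ is empty. Let $w_j$ be the
supremum of $w(E_\rho,V)$ over $V\in\V_j$, with $w_j=0$ if $\V_j$ is empty. By
\eqref{eqn:narrow}, it remains to prove that $w_0\le L^{-k}$.

Fix $j<J$ and $V\in\V_j$. Choose $I\subset[N]$ with $|I|=\rk_V(I)=\spn(V)$. On $V$, every
coordinate is a linear combination of those in $I$. Hence
\begin{equation}\label{eqn:basis}
\rk_U(I)=\spn(U)\ge\dim U\qquad\hbox{for every irreducible cone }U\subset V.
\end{equation}
Choose any set $S\subset I$ with $|S|=\lfloor(1-6\gamma)k\rfloor$. Let $G\ge2$ be a large
constant, to be specified below.

\begin{definition}[Stable and unstable vectors]
A vector $x\in E_\rho\cap V$ is \emph{unstable} if $p_{S'}(x)\ge G\rho$ for some
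$S'\subset S$ with $|S\setminus S'|\le\gamma k$. Otherwise it is \emph{stable}. We write
$E_{\rm u}$ and $E_{\rm s}$ for the sets of unstable and of stable vectors.
\end{definition}

\begin{lemma}[Unstable vector bound]\label{lemma:unstable}
For large $k$,
$$w(E_{\rm u},V)\le(q+1)^k\big(16^k(G-1)^{-t}+w_{j+1}\big).$$
\end{lemma}

\begin{lemma}[Stable vector bound]\label{lemma:stable}
There is a constant $C$, depending only on $G,K,\eps$ and $\Sigma$, such that for $k$ large
in terms of these parameters,
$$w(E_{\rm s},V)\le C^k(\rho+2k^{-1/5})^{\gamma k}.$$
\end{lemma}

Assume these lemmas for the moment, and put
$$\alpha=16^k(G-1)^{-t}+C^k(\rho_0+2k^{-1/5})^{\gamma k}.$$
Then $w_j\le(q+1)^k(w_{j+1}+\alpha)$ and $w_J=0$, so that
$$w_0\le J(q+1)^{Jk}\alpha.$$
The number $J$ does not depend on $G$, and $t\ge\gamma k/(2J)$ for large $k$. We choose
first $G$ large, then $\rho_0$ small, and then $k$ large. This gives $w_0\le L^{-k}$, and
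Theorem \ref{theorem:rich} follows.

\section{Treatment of unstable vectors}\label{section:unstable}

In this section we prove Lemma \ref{lemma:unstable}. For each $x\in E_{\rm u}$, there are
$S'\subset S$ with $|S\setminus S'|\le\gamma k$ and $a\in\Sigma^{S'}$ such that
$$\P(R_{S'}\cdot x=a\cdot x)\ge G\rho.$$
There are at most $(q+1)^k$ pairs $(S',a)$. By (W2), at the cost of this factor we may
pass to a set $E\subset E_{\rm u}$ on which the pair is constant.

Put $Y=R_{S'}-a$. If $U\subset V$ is irreducible and $\rk_U(S')\ge(1-\eps)k$, then Lemma
\ref{lemma:odlyzko} gives
$$\P(Y|_U=0)\le q^{-(1-\eps)k}\le\rho,$$
so $Y$ cuts $(E,U)$ with gain $G-1\ge1$. Starting from $V$, make such cuts until either $t$
cuts have been made or $\rk_U(S')<(1-\eps)k$.

In the first case, (W1) gives $w(E,V)\le16^k(G-1)^{-t}$. In the second case we have
$\dim U\ge\dim V-t$. Since $|S'|\ge(1-7\gamma)k-1$ and $\eps=10\gamma$, we also get from
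\eqref{eqn:basis} that
$$\spn(U)=\rk_U(I)\le|I|-|S'|+(1-\eps)k\le\spn(V)-\gamma k.$$
Thus $U\in\V_{j+1}$ and $w(E,V)\le w(E,U)\le w_{j+1}$. The lemma is proved.

\section{Treatment of stable vectors}\label{section:stable}

We turn to Lemma \ref{lemma:stable}. In this section, implied constants may depend on
$G,K,\eps$ and $\Sigma$, but not on $\rho$. The first three steps each lose a factor
$e^{O(k)}$ in the weight. The gain comes in the fourth.

\vskip2mm\noindent
{\it Step 1: a set of coordinates on which the concentration has settled.}
Put $\delta=\gamma/(10K)$ and $\ell=\lceil\delta^{-1}\log G\rceil$. Partition
$I\setminus S$ into $O(1)$ blocks, each of size at most $\gamma k/\ell$.

Let $x\in E_{\rm s}$, and start with $S^*=S$. As long as there is a block $T$ with
$p_{S^*\cup T}(x)<(1-\delta)p_{S^*}(x)$, add such a block to $S^*$. Initially
$p_{S^*}(x)<G\rho$ by stability, and at all times $p_{S^*}(x)\ge p(x)\ge\rho$. So at most
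$\ell$ blocks are added. At the end $|S^*|\le(1-5\gamma)k$, and
\begin{equation}\label{eqn:plateau}
p_{S^*\cup T}(x)\ge(1-\delta)p_{S^*}(x)\quad\hbox{for every block }T\subset I\setminus S^*.
\end{equation}
Choose also $a\in\Sigma^{S^*}$ with $\P(R_{S^*}\cdot x=a\cdot x)\ge\rho$. There are
$O(q^k)$ possible pairs $(S^*,a)$. By (W2), we may pass to a set $E\subset E_{\rm s}$ on
which the pair is constant.

\vskip2mm\noindent
{\it Step 2: cutting down to bounded rank.}
Put $Y=R_{S^*}-a$. If $\P(Y|_U=0)<\rho/2$, then $Y$ cuts $(E,U)$ with gain $1/2$. Starting
from $V$, make such cuts for as long as this inequality holds. Each cut lowers
$\rk_U(S^*)$, because a form supported on $S^*$ which was non-zero on the cone becomes zero.
So there are at most $|S^*|$ cuts, and we lose a factor of at most $2^k$. The final cone
$U$ has
$$\dim U\ge(1-2\gamma)k-(1-5\gamma)k=3\gamma k,$$
and the set
$$Z=\{b\in\Sigma^{S^*}:(b-a)|_U=0\}$$
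satisfies $\P(R_{S^*}\in Z)\ge\rho/2$.

Let $F\subset\R^{S^*}$ be the orthogonal complement of $Z-a$. Since $a\in Z$, the number
$d=\dim F$ is the codimension of the affine hull of $Z$. We claim that $d=O(1)$. Apply Lemma
\ref{lemma:increment} with $u=\lfloor\gamma k\rfloor$, and let $T\subset S^*$ be the
resulting set. Take any $x\in E\cap U$. The event $R_{S^*}\in Z$ implies
$R_{S^*}\cdot x=a\cdot x$. Therefore, for large $k$ and $d\ge1$,
$$c\,(d-1)\frac{\gamma^2}{2}\cdot\frac\rho2\le p_{S^*\setminus T}(x)
\le p_{S\setminus T}(x)<G\rho,$$
where the last inequality holds because $x$ is stable. This proves the claim. The forms in
$Z-a$ vanish on $U$ and span a space of dimension $|S^*|-d$, so we also have
\begin{equation}\label{eqn:rank}
\rk_U(S^*)\le d=O(1).
\end{equation}

\vskip2mm\noindent
{\it Step 3: making the lists independent of the vector.}
For each $x\in E\cap U$, choose a real model $y$. By \eqref{eqn:model}, the restriction of
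$y$ to $S^*$ lies in $F$. The \emph{order type} of $x$ is the list of signs (positive,
negative or zero) of the numbers $(b-b')\cdot y$, for $b,b'\in\Sigma^{S^*}$. A family of $H$
linear forms on a real space of dimension $d$ has at most $(2H+1)^d$ sign patterns. Hence
there are at most
$$(2q^{2k}+1)^d=e^{O(k)}$$
order types. The order type determines which vectors $b$ give the same value $b\cdot y$,
which of these values are popular for $S^*$, and how the popular values are ordered.

By \eqref{eqn:plateau}, we can apply Lemma \ref{lemma:list} to $y$, $S^*$ and each block
$T\subset I\setminus S^*$. Choose $b_T\in\Sigma^{S^*}$ with $b_T\cdot y=z_T$. Put $d_i=0$
for the indices that the lemma excludes. For large $k$, the number of these indices in all
the blocks together is at most
\begin{equation}\label{eqn:bad}
5\delta Kk+O(\sqrt k)\le\gamma k.
\end{equation}
There are $e^{O(k)}$ possibilities for the order type, the vectors $b_T$ and the numbers
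$d_i$, $i\in I\setminus S^*$. By (W2), we may pass to a set $E'\subset E\cap U$ on which all
of them are constant.

For each block $T\subset I\setminus S^*$, form a set $\mathcal L_T\subset\Sigma^{S^*}$ by
taking one vector $b$ for each popular value $b\cdot y$ that is at most $k^{-1/5}/\rho$
places away from $b_T\cdot y$. This can be done using only the order type and $b_T$, so
$\mathcal L_T$ does not depend on $x\in E'$. We have
$$|\mathcal L_T|\le1+2k^{-1/5}/\rho.$$
Let $i\in T$ with $d_i\ne0$. By Lemma \ref{lemma:list} and \eqref{eqn:model}, each
$x\in E'$ satisfies
\begin{equation}\label{eqn:relation}
d_ix_i+(b_T-b)\cdot x=0\qquad\hbox{for some }b\in\mathcal L_T.
\end{equation}

\vskip2mm\noindent
{\it Step 4: cuts with a large gain.}
Let $U'\subset U$ be an irreducible cone with $\dim U'>\gamma k+d$. By \eqref{eqn:basis},
\eqref{eqn:rank} and \eqref{eqn:bad}, there is $i\in I\setminus S^*$ with $d_i\ne0$ such
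that, on $U'$, the coordinate $x_i$ is not a linear combination of the coordinates in $S^*$.
Let $T$ be the block containing $i$. Let $Y$ be the linear form in \eqref{eqn:relation},
with $b$ uniform on $\mathcal L_T$. Then $Y|_{U'}$ is never zero, and $Y$ vanishes at any
given $x\in E'$ with probability at least $1/|\mathcal L_T|$. Hence $Y$ cuts $(E',U')$ with
gain
$$(\rho+2k^{-1/5})^{-1}\ge1.$$
Since $\dim U\ge3\gamma k$, we can make $\lceil\gamma k\rceil$ such cuts in succession. By
(W1),
$$w(E',U)\le16^k(\rho+2k^{-1/5})^{\gamma k}.$$
Multiplying by the losses in Steps 1--3, we obtain Lemma \ref{lemma:stable}.

\section{Proofs of Theorems \ref{theorem:main} and \ref{theorem:extra}}
\label{section:proofs}

Let $X$ have dimension at most $k$ and degree $D$, and let $m=k+j$ with $j\ge0$ fixed. Fix
$0<\eps<1$ and $L\ge q$, and let $\rho_0$ be given by Theorem \ref{theorem:rich}. We claim
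that
\begin{equation}\label{eqn:dense}
\pi(\{x\in X:p(x)\le\rho_0\})\le D\big((2k)^{j+1}q^{-(1-\eps)(j+1)k}+L^{-k}\big).
\end{equation}
It suffices to treat each irreducible component $V$ separately. If $\dim V<k$, we replace
$V$ by $V\times\C^{k-\dim V}$ and append random columns to $A$. This does not change the
degree, and $p((x,0))=p(x)$. So we may assume that $\dim V=k$. The two terms in
\eqref{eqn:dense} now come from Lemma \ref{lemma:bezout}, with $\sigma=q^{-(1-\eps)k}$, and
from Theorem \ref{theorem:rich}(i).

By \eqref{eqn:support}, the remaining non-zero points of $X$ have at most $s$ non-zero
coordinates, where $s$ is a constant depending on $\rho_0$. Let $E$ be the set of all
non-zero vectors with at most $s$ non-zero coordinates.

\begin{proof}[Proof of Theorem \ref{theorem:main}]
Take $j=0$ and $L=q$. Let $V$ be an irreducible cone of dimension $e>s$. At least $e$
coordinates are not identically zero on $V$. If $Y$ is one of them, chosen uniformly, then
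$Y$ vanishes at any given $x\in E$ with probability at least $(e-s)/e$. Apply Lemma
\ref{lemma:cut} repeatedly to each component of $X$, until the dimension is at most $s$.
Then apply Lemma \ref{lemma:bezout} with $\sigma=1/q$. This gives
$$\pi(E\cap X)\le D\Big(\prod_{e=s+1}^k\frac e{e-s}\Big)k^{s-1}q^{-(k+1-s)}
\le D\,k^{2s}q^{s-k}.$$
Combining this with \eqref{eqn:dense}, we get $\pi(X\setminus\{0\})\le Dq^{-(1-2\eps)k}$ for
$k$ large in terms of $\eps$ and $\Sigma$. As $\eps$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:extra}]
Take $L=q^{j+1}$ and $\eps=\min(\frac12,\frac c{2j+2})$. The right side of
\eqref{eqn:dense} is then $\exp(-\Omega(k))$. If $\ker A$ meets $E$, some column of $A$ lies
in the span of at most $s-1$ other columns. A vector in a given subspace of dimension at most
$s-1$ is determined by $s-1$ suitable coordinates. So for a fixed choice of columns, this has
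probability at most $q^{s-1-m}$. Hence $\pi(E)\le sN^sq^{s-1-m}=\exp(-\Omega(k))$.
\end{proof}

\section{Proof of Theorem \ref{theorem:rank}}\label{section:rank}

Now $\Sigma=\{-1,1\}$, $N=n^2$, and the rows of $A$ are $B_1,\dots,B_k$. Put $h=2r$, and let
$X$ be the cone of $n\times n$ matrices of rank at most $h$. Its elements are exactly the
differences of two matrices of rank at most $r$, so the failure probability is
$\pi(X\setminus\{0\})$. The cone $X$ is irreducible, of dimension $h(2n-h)=k$
\cite[Proposition 12.2]{Harris}. Note that $4(n-1)\le k\le n^2$. We need two more facts about
$X$.

\begin{lemma}\label{lemma:degree}
We have $\deg X\le2^{k-h^2}$.
\end{lemma}

\begin{proof}
By Giambelli's formula \cite[Example 19.10]{Harris},
$$\deg X=\prod_{i=0}^{n-h-1}\frac{(n+i)!\,i!}{(h+i)!\,(n-h+i)!}.$$
By MacMahon's formula \cite[Section 7.21]{Sta}, this is the number of plane partitions in an
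$(n-h)\times(n-h)\times h$ box. Such a plane partition is determined by its $h$ layers. Each
layer is a Young diagram in a square of side $n-h$, and there are at most $4^{n-h}$ of these.
Thus $\deg X\le2^{2h(n-h)}=2^{k-h^2}$.
\end{proof}

\begin{lemma}\label{lemma:span}
Let $h<n/3$. Every irreducible cone $V\subset X$ with $\dim V\ge3k/4$ has
$\spn(V)\ge n^2/64$.
\end{lemma}

\begin{proof}
Consider the linear spaces $\Lambda\subset\C^{n\times n}$ of dimension $\spn(V)$ with
$\dim(\Lambda\cap X)\ge3k/4$. They form a non-empty subset of a Grassmannian, and this subset
is closed by the upper semicontinuity of fibre dimension. It is invariant under the maps
$x\mapsto g_1xg_2^T$, where $g_1,g_2$ are invertible and upper triangular. These maps form a
connected solvable group, so Borel's fixed point theorem \cite[Section 21.2]{Hum} provides a
$\Lambda$ in the subset that is fixed by all of them.

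Invariance under diagonal $g_1,g_2$ shows that $\Lambda$ is spanned by matrix units.
Invariance under the whole group shows that if the unit at $(i,j)$ lies in $\Lambda$, then so
does the unit at $(i',j')$ whenever $i'\le i$ and $j'\le j$.

Put $a=\lfloor n/8\rfloor$, and suppose that $\dim\Lambda<(a+1)^2$. Then each
$x\in\Lambda$ has the form
$$x=\begin{pmatrix}x_0&x_1\\x_2&0\end{pmatrix},$$
where $x_0$ is $a\times a$. If $x\in X$, then $x_0$ has rank at most $h$, and the ranks
$h_1,h_2$ of $x_1,x_2$ satisfy $h_1+h_2\le h$. The $u\times v$ matrices of rank at most $\ell$
form a set of dimension at most $\ell(u+v)$. It follows that
$$\dim(\Lambda\cap X)\le2ah+hn\le\tfrac54hn<\tfrac34h(2n-h)=\tfrac34k,$$
a contradiction. Hence $\spn(V)=\dim\Lambda\ge(a+1)^2\ge n^2/64$.
\end{proof}

Let $\rho_0$ and $K$ be given by Theorem \ref{theorem:rich} with $L=8$ and $\eps=1/2$, and
put $c_2=1/(256K)$.

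Suppose first that $r>c_2n$. Then $h^2\ge4c_2^2k$. By Theorem \ref{theorem:main} and Lemma
\ref{lemma:degree},
$$\pi(X\setminus\{0\})\le2^{-h^2+o(k)}=\exp(-\Omega(k)).$$

Suppose now that $r\le c_2n$. Then $h<n/3$ and $Kk\le4Krn\le n^2/64$. By Lemma
\ref{lemma:span}, Theorem \ref{theorem:rich}(ii) applies to $X$. Combining it with Lemma
\ref{lemma:bezout} for $\sigma=8^{-k}$, and with Lemma \ref{lemma:degree}, we obtain
$$\pi(\{x\in X:p(x)\le\rho_0\})\le(k+1)8^{-k}\deg X\le(k+1)4^{-k}.$$

If $\ker A$ contains a non-zero $x$ with $p(x)>\rho_0$, then by \eqref{eqn:support} the matrix
$A$ has a minimal dependent set of $u$ columns, where $2\le u\le s$ and $s$ is an absolute
constant. Consider first $u\ge3$. The relation among these columns is real, has no zero
coefficient, and is determined up to scaling by $u-1$ sign vectors of length $u$. So it
belongs to a list of bounded size. By Erd\H os' inequality \cite{Erd}, a row satisfies a given
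relation of this kind with probability at most
$\binom u{\lfloor u/2\rfloor}2^{-u}\le3/8$. The total contribution of the case $u\ge3$ is
therefore $O(N^s(3/8)^k)=o(2^{-k})$.

In the case $u=2$, two columns of $A$ are equal or opposite. This always causes failure, since
a matrix with two non-zero entries has rank at most $2\le h$. There are $N(N-1)$ such events.
Each has probability $2^{-k}$, and any two of them occur together with probability at most
$4^{-k}$. By the Bonferroni inequalities, their union has probability
$N(N-1)2^{-k}+O(N^44^{-k})$. We conclude that
$$\pi(X\setminus\{0\})=(1+o(1))\,n^42^{-k}.$$
Since $k\ge4(n-1)$, this is also $\exp(-\Omega(k))$, and the proof is complete.

\end{document}
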